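# Thermalization and condensation for lattice wave kinetic equations far from equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an entropy–entropy production inequality for the classical phonon Boltzmann equation in dimension $d\ge2$. It requires no smallness, symmetry, smoothness or pointwise bound on the spectrum. It gives exponential thermalization of large data when the equilibrium is bounded, and convergence to a Rayleigh–Jeans spectrum plus a condensate for supercritical data. For the elastic beam lattice with three-wave collisions alone, we determine all ergodic classes and collision invariants, and show that smooth solutions can be forced to become unbounded.

## 1. Introduction

Does the kinetic equation of a weakly anharmonic lattice bring an arbitrary spectrum to thermal equilibrium?

**Previous results.**

- Spohn [S1, S2] formulated the ergodicity condition, proved local existence, and classified the invariants of four-wave collisions.
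- Relaxation is known near equilibrium, on lattices [BK, GLM, MX] and for Schrödinger waves [M, EM].
- For large data, condensation and long-time behaviour are known for isotropic equations [EV, CL, ST]. Lattices have no isotropic reduction. The anisotropic global theory for bosons [LL] needs a smallness assumption.
- Escobedo, Germain, La and Menegaki [EGLM] determined the entropy maximizers on tori, which may contain a condensate. They asked whether global solutions converge to these singular maximizers, or whether ergodicity breaks down.
- Rumpf, Soffer and Tran [RST] showed that the three-wave equation of the beam lattice is not ergodic. Their main theorem asserts that global classical solutions converge to $1/(a\omega)$ on each collision class of positive measure. That assertion is false as stated, because crystal momentum is also conserved (§7).

I know of no valid earlier large-data relaxation theorem for a lattice wave kinetic equation.

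**What is new.** Theorem 1 is the analogue for lattice waves of Cercignani's conjecture (see [V] for gases). Theorem 2 deduces thermalization with rates and answers the question of [EGLM]. It also shows that any positive four-wave coupling removes the ergodicity breaking of [RST]. Theorem 3 solves the ergodicity problem for their pure three-wave model and corrects the relaxation statement.

**Scope.** I do not exclude finite-time blow-up. Theorem 2 holds for the exact equation throughout its lifespan. It also holds for all time for a standard type of truncation, uniformly as the truncation is removed.

## 2. Setting and results

Give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ its probability measure $dk$. Let $\omega>0$ be smooth, with minimum $\omega_-$, maximum $\omega_+$ and velocity $v=\nabla\omega$.

We allow collision types $\tau=22,21,31$, with signs
$$(\epsilon_i)=(+,+,-,-),\qquad(+,+,-),\qquad(+,+,+,-).$$
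Write $\varphi_i=\varphi(k_i)$, $\Delta\varphi=\sum_i\epsilon_i\varphi_i$ and $\Pi f=\prod_i f_i$. Let $\Gamma_\tau$ be the set where $\sum\epsilon_ik_i=0$ in $\mathbb T^d$, $\Delta\omega=0$, and the $v_i$ are not all equal. It is a manifold carrying the smooth positive measure $\sigma_\tau=\delta(\sum\epsilon_ik_i)\,\delta(\Delta\omega)$. Let $\Gamma_\tau^\circ$ be the open subset where the $v_i$ are pairwise distinct.

Given kernels $K_\tau\ge0$, put $\mu_\tau=K_\tau\sigma_\tau$ and $\mu=\sum_\tau\mu_\tau$. The equation is $\partial_tf=Q_N(f)$, where
$$\int Q_N(f)\varphi\,dk=\int\theta_N\,\Pi f\,\Delta(1/f)\,\Delta\varphi\,d\mu .\tag{1}$$
For $N=\infty$ we set $\theta_N=1$, which is the usual wave kinetic equation. For $1\le N<\infty$ we set $\theta_N=\min\{1,N/f_{(2)}\}^2$, where $f_{(2)}$ is the second largest of the $f_i$. This truncation only slows collisions in which two occupation numbers exceed $N$.

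The entropy and its production are
$$S(f)=\int\log f\,dk,\qquad D_N(f)=\int\theta_N\,\Pi f\,\big(\Delta(1/f)\big)^2d\mu .$$

Theorems 1 and 2 assume:

- **(A1)** $d\ge2$ and $\det\nabla^2\omega\ne0$ almost everywhere.
- **(A2)** $K_{22}$ is continuous and positive on $\Gamma_{22}^\circ$. The other kernels may vanish.
- **(A3)** The marginal of $\mu$ in each $k_i$ has bounded density.

The main example is the beam lattice
$$\omega(k)=\omega_0+\sum_{j=1}^3 2(1-\cos k^j),\tag{2}$$
which is also the discrete Schrödinger dispersion. We check (A3) for it, and for the Klein–Gordon lattice, in §3.

Throughout, $f_0>0$ and $f_0,1/f_0\in L^\infty$. By Lemma 5, there is a unique maximal solution $f_N$, and it is global if $N<\infty$.

### The equilibrium

Put $M=\int f_0$ and $E=\int\omega f_0$. We define a space $\mathcal I$ of invariants, a function $\psi_*\in\mathcal I$, and a condensate mass $m$.

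If $\mu_{21}+\mu_{31}\ne0$, let $\mathcal I=\mathbb R\omega$, $\psi_*=\omega/E$ and $m=0$.

Otherwise let $\mathcal I=\operatorname{span}\{1,\omega\}$ and, following [EGLM],
$$e_\pm=\omega_\pm\mp\Big(\int|\omega-\omega_\pm|^{-1}dk\Big)^{-1}.$$

- If $e_-<E/M<e_+$, choose $\psi_*\in\mathcal I$ strictly positive such that $1/\psi_*$ has mass $M$ and energy $E$. Put $m=0$. Such a choice exists: the energy-to-mass ratio of $1/[(1-s)(\omega-\omega_-)+s(\omega_+-\omega)]$ is continuous on $0<s<1$, with limits $e_-$ and $e_+$. Here we use that level sets of $\omega$ are null, by (A1).
- If $E/M\le e_-$ or $E/M\ge e_+$, use the corresponding sign and put $\psi_*=|\omega-\omega_\pm|/|E-\omega_\pm M|$. Then $m=M-\int1/\psi_*\ge0$.

In all cases, with $k_*$ a minimum point of $\psi_*$,
$$\int\varphi f_0=\int\frac{\varphi}{\psi_*}+m\varphi(k_*)\quad(\varphi\in\mathcal I),\qquad\int\psi_*f_0=1.\tag{3}$$
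Data with $m>0$ exist, for example, when $d\ge3$ and the minima of $\omega$ are nondegenerate.

Let $\mathcal A$ be the set of positive $f\in L^1$ with $S(f)\ge S(f_0)$ and $\int\varphi f=\int\varphi f_0$ for all $\varphi\in\mathcal I$. With $\Phi(u)=u-1-\log u$, define on $\mathcal A$
$$H(f)=S(1/\psi_*)-S(f)=\int\Phi(\psi_*f)\,dk .$$
The constants in the next two theorems depend only on $\omega,\mu,M,E$ and $S(f_0)$.

**Theorem 1 (entropy production).** There are $N_0,c>0$ such that, for all $f\in\mathcal A$ and $N_0\le N\le\infty$,
$$D_N(f)\ge\begin{cases}c\,H(f)&\text{if }\min\psi_*>0,\\ c\,H(f)^{1+d/2}&\text{if }\min\psi_*=0.\end{cases}$$

**Theorem 2 (thermalization and condensation).** Let $N_0\le N\le\infty$. Throughout the lifespan of $f_N$,
$$\|\psi_*f_N(t)-1\|_{L^1}\le\begin{cases}Ce^{-ct}&\text{if }\min\psi_*>0,\\ C(1+t)^{-1/d}&\text{if }\min\psi_*=0.\end{cases}\tag{4}$$
For a global solution, every weak limit point as $t\to\infty$ is $dk/\psi_*$ plus a nonnegative measure of mass $m$ on $\{\psi_*=0\}$. In particular, if $k_*$ is the only zero,
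$$f_N(t)\,dk\rightharpoonup\frac{dk}{\psi_*}+m\,\delta_{k_*}.$$
If this zero is also nondegenerate and $m>0$, then $\|f_N(t)\|_\infty\ge ct$ throughout the lifespan.

During the lifespan of $f_\infty$, we have $f_N(t)=f_\infty(t)$ for all large $N$. At every time, even after a possible blow-up, each weak limit point of $f_N(t)\,dk$ as $N\to\infty$ satisfies (4) in total variation. I do not claim that these measures solve (1), which is undefined for general measures.

### Three-wave collisions alone

For (2), let $U=U_1\cup U_2$, where
$$U_1=\Big\{\sum_j\big(2|\sin\tfrac{k^j}2|-1\big)^2<3-\omega_0\Big\},\qquad U_2=\Big\{\sum_j\big(2|\cos\tfrac{k^j}2|-1\big)^2<3-\omega_0\Big\}.$$
An *invariant* is a measurable function on $U$ with $\Delta\psi=0$ almost everywhere on $\Gamma_{21}$. Two modes are in the same *class* if a finite chain of collisions in $\Gamma_{21}^\circ$ joins them. We represent $k$ in $(-\pi,\pi]^3$.

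**Theorem 3.** Take (2) with $0<\omega_0<3$ and $\mu=\mu_{21}$, where $K_{21}$ is continuous and positive on $\mathbb T^9$.

**(a)** Almost every collision has all its modes in $U$. The classes and invariants are as follows.

| Range | Classes in $U$ | Invariants on each class | Total dimension |
|---|---|---|---|
| $0<\omega_0<2$ | one | $a\omega$ | 1 |
| $2\le\omega_0<6\sqrt2-6$ | one per octant | $a\omega+b\cdot k$ | 32 |
| $6\sqrt2-6\le\omega_0<3$ | one per octant | $a\omega+b\cdot k+c(\mathbf 1_{U_1}+2\,\mathbf 1_{U_2})$ | 40 |

**(b)** Let $2<\omega_0<3$, and let $f=f_N$ be global, with $1\le N\le\infty$. Every sequence $t_n\to\infty$ has a subsequence along which $f(t_n)\to1/\psi$ in measure on $U$, for an a.e. positive invariant $\psi$. If $\{f(t)\}$ is uniformly integrable, then $f(t)$ converges in $L^1(U)$ to the unique such spectrum with the same conserved quantities as $f_0$.

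**(c)** If $6\sqrt2-6\le\omega_0<3$, there are smooth positive data for which no sequence $f_N(t_n)$ with $t_n\to\infty$ is uniformly integrable. For these data the exact solution becomes unbounded in finite or infinite time.

## 3. Preliminaries

The tangent space of $\Gamma_\tau$ is given by
$$\sum\epsilon_i\dot k_i=0,\qquad\sum\epsilon_iv_i\cdot\dot k_i=0.$$
If $v_i\ne v_j$, these equations can be solved for $\dot k_i,\dot k_j$ with the other variations prescribed. Thus:

> **(S)** Where $v_i\ne v_j$, the projection that forgets $k_i$ and $k_j$ is a submersion.

A submersion pushes a smooth compactly supported density forward to a smooth density.

**Lemma 4.** Suppose the kernels are bounded. Then (A3) holds for (2) if $\omega_0>2$ or $K_{21}=0$. It also holds for $\omega^2=1+\sum_{j=1}^3 2(1-\cos k^j)$ with $K_{21}=0$.

*Proof.* For (2), fix all modes but two. These two have a prescribed sum or difference $a$. As a function of one of them,
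$$\Delta\omega=\text{const}+\sum_j\alpha_j\sin(y^j+c_j),$$
with $\alpha_j=4|\cos(a^j/2)|$ or $4|\sin(a^j/2)|$ respectively.

Under $dy$ the summands are independent, and their densities have $L^{3/2}$ norms $C\alpha_j^{-1/3}$. By Young's inequality, the marginal of $\sigma_\tau$ in the fixed modes has density at most
$$C(\alpha_1\alpha_2\alpha_3)^{-1/3}.\tag{5}$$
This is in $L^2(da)$, which settles the four-wave types. For type $21$ with $\omega_0>2$, the $\alpha_j$ are bounded below on resonant modes, by (13) below.

For the Klein–Gordon lattice, let $p_t(x)=\int e^{i(x\cdot k-t\omega)}dk$. Cuenin and Ikromov [CI] prove $\sup_x|p_t(x)|\le C(1+|t|)^{-7/6}$. With one mode fixed, the characteristic function of $\Delta\omega$ is bounded by $\sum_x|p_t(x)|^3\le\sup_x|p_t(x)|$. This is integrable in $t$, so the density is uniformly bounded. ∎

**Lemma 5.** Under (A3), equation (1) has a unique maximal solution that is $C^1$ in time with values in $L^\infty$, is positive, and has $1/f(t)\in L^\infty$. It continues as long as it stays bounded, and it is global if $N<\infty$. It conserves $\int\varphi f$ for bounded $\varphi$ with $\Delta\varphi=0$ $\mu$-a.e., and $\frac d{dt}S(f)=D_N(f)$.

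*Proof.* We have $\Pi f\,\Delta(1/f)=\sum_j\epsilon_j\prod_{l\ne j}f_l$. By (A3), $Q_N$ is therefore Lipschitz on bounded sets of positive functions in $L^\infty$.

In the coefficient of $\varphi_i$ in (1), the term $j=i$ is nonnegative and every other term contains $f_i$. Hence $Q_N(f)\ge-C(1+\|f\|_\infty)^2f$. This preserves a positive lower bound on any finite time interval where $f$ is bounded.

For finite $N$, we have $\|Q_N(f)\|_\infty\le CN^2\|f\|_\infty$, which gives global existence. The two identities follow by testing (1) with $\varphi$ and with $1/f$. ∎

We will repeatedly use two bounds, valid whenever $\int\omega f=E$ and $S(f)\ge S(f_0)$:
$$\int f\le\bar M:=E/\omega_-,\qquad\int|\log f|\le2\bar M-S(f_0).\tag{6}$$

## 4. A spectral gap using only regular collisions

The compactness argument below is the classical one, used also in [BK, M]. The description of the kernel is Spohn's [S2]. What we need in addition is a gap for a measure whose *pair* marginals are bounded.

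**Lemma 6.** Under (A1) and (A2), there are a measure $\nu\le\mu_{22}$ and constants $c_0,C_0>0$ such that:

1. every pair marginal of $\nu$ is at most $C_0\,dk\,dk'$;
2. its $k_1$-marginal is at least $c_0\,dk$;
3. $\int(\Delta\varphi)^2d\nu\ge c_0\|\varphi\|_2^2$ for all $\varphi\in L^2$ orthogonal to $1$ and $\omega$.

*Proof.* **Step 1: every mode has a regular collision.** By (A1), level sets of $v$ are nowhere dense. Given $k$, take any $k'$ with $v(k')\ne v(k)$ and $\det\nabla^2\omega(k')\ne0$. Consider
$$z(q)=(k,\ k',\ k+q,\ k'-q).$$
Near $q=0$, the equation $\Delta\omega=0$ defines a hypersurface $Z$, whose tangent space at $0$ is $(v(k)-v(k'))^\perp$.

For small nonzero $q\in Z$, the velocities $v_2,v_3,v_4$ are distinct, because $v$ is injective near $k'$. By (S), each of $k_2,k_3,k_4$ is then a submersion on the fibre $\{k_1=k\}$ near $z(q)$. On that part of the fibre, the conditions $v_j=v(k)$ for $j=2,3,4$ are nowhere dense. So $z(q)$ is a limit of points of $\Gamma_{22}^\circ$ with $k_1=k$.

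**Step 2: smooth invariants.** Suppose $\varphi$ is smooth and $\Delta\varphi=0$ on $\Gamma_{22}^\circ$. By Step 1, $\Delta\varphi(z(q))=0$ for small $q\in Z$. Differentiating at $0$ gives
$$(\nabla\varphi(k)-\nabla\varphi(k'))\wedge(v(k)-v(k'))=0.\tag{7}$$
By continuity, (7) holds for all $k,k'$.

Choose $a_1,a_2,a_3$ with noncollinear velocities. By (7), $\nabla\varphi(a_i)-\nabla\varphi(a_j)=\lambda_{ij}(v(a_i)-v(a_j))$. Summing around the triangle shows that the $\lambda_{ij}$ have a common value $\lambda$. Thus $e=\nabla\varphi-\lambda v-b$ vanishes at all three points, for some constant vector $b$.

By (7), $e(k)$ is parallel to each $v(k)-v(a_i)$. These vectors span at least a plane, so $e=0$. Integration over the torus gives $b=0$. Hence $\varphi\in\operatorname{span}\{1,\omega\}$.

**Step 3: the gap.** Call $\rho\in C_c^\infty(\Gamma_{22}^\circ)$ *admissible* if $0\le\rho\le K_{22}$ and $\nu=\rho\sigma_{22}$ has an everywhere positive $k_1$-marginal density. Admissible functions exist by Step 1, (S) and compactness of the torus.

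By (S), all pair marginals of $\nu$ are smooth. Therefore
$$\int(\Delta\varphi)^2d\nu=\langle(w+T)\varphi,\varphi\rangle,$$
where $w$ is a smooth positive function and $T$ has a smooth symmetric kernel. The operator $w+T$ is nonnegative and Fredholm. Its kernel is finite dimensional and consists of smooth functions, and it has a gap on the orthogonal complement.

Choose an admissible $\rho$ minimizing the dimension of this kernel. Suppose a kernel element had $\Delta\varphi\ne0$ at some point of $\Gamma_{22}^\circ$. Averaging $\rho$ with a bump at that point would lower the dimension. So Step 2 applies, and the kernel is $\operatorname{span}\{1,\omega\}$. ∎

## 5. Proof of Theorems 1 and 2

The entropy bound says that $f$ has moderate size outside a small set. The gap of Lemma 6 survives the deletion of any small set. Each deleted mode can then be compared with three moderate ones. This last step resembles self-correction in linearity testing [BLR].

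**Proposition 7.** There are $N_0,C$ such that each $f\in\mathcal A$ admits $\psi\in\mathcal I$ with $\|\psi\|_{C^2}\le C$ and
$$J:=\int f\,(1/f-\psi)^2dk\le C\,D_N(f)\qquad(N\ge N_0).\tag{8}$$

*Proof.* Fix a small $\varepsilon>0$, depending only on $\omega$ and $\mu$. By (6), we can choose $A>1$, uniformly over $\mathcal A$, so that
$$G=\{A^{-1}\le f\le A\}\quad\text{satisfies}\quad|G^c|\le\varepsilon .$$
Set $N_0=A$. Then $\theta_N=1$ whenever at most one mode lies outside $G$.

Let $g=1/f$, and let $\psi$ be its $L^2(G)$-projection onto $\operatorname{span}\{1,\omega\}$. Norms on that space are equivalent, and
$$\|\psi\|_2^2\le A^2+\varepsilon\|\psi\|_\infty^2.$$
So $\|\psi\|_{C^2}\le CA$ if $\varepsilon$ is small. The function $\varphi=(g-\psi)\mathbf 1_G$ is orthogonal to $1$ and $\omega$ on the whole torus.

*Moderate modes.* On $G^4$ we have $\Delta\varphi=\Delta g$ and $\Pi f\ge A^{-4}$. Off $G^4$,
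$$(\Delta\varphi)^2\le4\sum_{i\ne j}\varphi_i^2\,\mathbf 1_{G^c}(k_j).$$
Parts 1 and 3 of Lemma 6 give
$$c_0\|\varphi\|_2^2\le A^4D_N(f)+48C_0\varepsilon\|\varphi\|_2^2 .$$
Taking $96C_0\varepsilon\le c_0$, we obtain
$$\|\varphi\|_2^2\le C\,D_N(f).\tag{9}$$

*All modes.* Let $\nu'$ be the restriction of $\nu$ to $\{k_2,k_3,k_4\in G\}$. Its first marginal has density at least $c_0-3C_0\varepsilon\ge c_0/2$. On this set,
$$g_1-\psi_1=\Delta g-\varphi_2+\varphi_3+\varphi_4,\qquad f_1\le A^3\,\Pi f.$$
Square the identity, multiply by $f_1$ and integrate against $\nu'$. The pair marginal bound yields
$$\frac{c_0}2\int f(g-\psi)^2\le4A^3D_N(f)+12C_0\bar M\|\varphi\|_2^2 .$$
Together with (9), this proves (8) when $\mathcal I=\operatorname{span}\{1,\omega\}$.

*Number-changing collisions.* Suppose $\mu_\tau\ne0$ for $\tau=21$ or $31$, and write $\psi=a+b\omega$. On $\Gamma_\tau$, $\Delta\psi$ equals $a$ or $2a$. When all modes lie in $G$, it follows that
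$$a^2\le5\Big((\Delta g)^2+\sum_i\varphi_i^2\Big).$$
By (A3), these collisions carry at least half the mass of $\mu_\tau$ if $\varepsilon$ is small. Integrating and using (9) gives $a^2\le CD_N(f)$. Since $\int f\le\bar M$, we may replace $\psi$ by $b\omega$ in (8). ∎

**Proof of Theorem 1.** We may assume $J<\infty$, so that $g\in L^1$. Put $u=\psi_*f$. We use the elementary inequality
$$\Phi(s)\le\Phi(s)+\Phi(1/s)=(1-s)^2/s.\tag{10}$$

*Case $\min\psi_*>0$.* Here $m=0$, so $1/\psi_*-f$ is orthogonal to $\mathcal I$ by (3). By Cauchy–Schwarz,
$$X:=\int\frac{(1-u)^2}u=\int(g-\psi_*)\Big(\frac1{\psi_*}-f\Big)=\int(g-\psi)\Big(\frac1{\psi_*}-f\Big)\le\Big(\frac{JX}{\min\psi_*}\Big)^{1/2}.$$
Since $X$ is finite, $H(f)\le X\le J/\min\psi_*$. Now apply (8).

*Case $\min\psi_*=0$.* Here $\mathcal I$ contains the constants. For every strictly positive $\tilde\psi\in\mathcal I$, (3) gives
$$\int\Phi(\tilde\psi f)-H(f)=\int\Phi(\tilde\psi/\psi_*)+m\tilde\psi(k_*)\ge0.\tag{11}$$

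The function $\psi$ in (8) may be negative somewhere. Let $\delta=\max(0,-\min\psi)$. If $\delta>0$, the $C^2$ bound shows that $\psi\le-\delta/2$ on a ball of radius $c\sqrt\delta$. Where $\psi<0$, we have $f(g-\psi)^2\ge4|\psi|$. Hence
$$\delta^{1+d/2}\le CJ.$$

For any positive $\eta\ge\delta$, take $\tilde\psi=\psi+2\eta\ge\eta$. By (10) and (11),
$$H(f)\le\int\frac{f(g-\tilde\psi)^2}{\tilde\psi}\le\frac{2J}\eta+8\bar M\eta .$$
Choose $\eta=\delta+\sqrt J$, or let $\eta\downarrow0$ if $J=0$. Since $d\ge2$, this gives $H(f)\le CJ^{2/(d+2)}$ for $J\le1$. For $J>1$ the same bound follows from $H(f)\le H(f_0)$. Apply (8). ∎

**Proof of Theorem 2.** By Lemma 5, $f=f_N$ stays in $\mathcal A$ and $H'=-D_N$. Theorem 1 gives $H\le Ce^{-ct}$ in the first case and $H\le C(1+t)^{-2/d}$ in the second.

The function $u=\psi_*f$ is a probability density and $H=-\int\log u$. Pinsker's inequality gives $\|u-1\|_1\le\sqrt{2H}$, which proves (4).

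The signed measure $(f-1/\psi_*)\,dk$ has mass $m$ and bounded total variation. By (4), it tends to zero in variation outside every neighbourhood of the null set $\{\psi_*=0\}$. This identifies the limit points.

Finally, let $m>0$ and $\psi_*\asymp|k-k_*|^2$. Write $B_r$ for balls about $k_*$, and fix $r$ with $2\int_{B_r}1/\psi_*\le m/4$. For $t$ beyond a fixed time, (4) gives $\int_{B_r}f\ge3m/4$. Since $u\le2\Phi(u)+2$,
$$\int_{B_r\setminus B_R}f\le CR^{-2}H+m/4 .$$
For $R=C't^{-1/d}$ with $C'$ large, the right side is at most $m/2$. Then $B_R$ contains mass at least $m/4$, so $\|f\|_\infty\ge ct$. At earlier times use $\|f\|_\infty\ge M$. ∎

We also obtain global solutions of the exact equation with arbitrarily large amplitude.

**Corollary 8.** Take (2) with $\mu=\mu_{22}$, a bounded kernel satisfying (A2), $N=\infty$ and $\min\psi_*>0$. There is $c_1>0$ with the following property. If $\|f(t_0)\|_\infty^6H(f(t_0))\le c_1$ at some time $t_0$, then $f$ is global and converges to $F=1/\psi_*$ exponentially in $L^\infty$. If there is no such time, then $\|f(t)\|_\infty\ge ce^{ct}$ throughout the lifespan.

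*Proof.* Write $Q_\infty(f)=P[f]-R[f]f$, where $P$ is cubic and $R$ is quadratic in the other modes. Lemma 6(2) gives $R[F]=P[F]/F\ge c$.

Set $B=4(1+\|f(t_0)\|_\infty+\|F\|_\infty)\le C\|f(t_0)\|_\infty$. The pair density (5) is in $L^2$. So, while $f\le B$,
$$\|(\partial_t+R[F])(f-F)\|_\infty\le CB^2\|f-F\|_2\le CB^{5/2}H^{1/4}.$$
For small $c_1$, Duhamel's formula gives $f\le3B/4$, so this bound persists for all time. The same formula transfers the exponential decay of $H$ to $\|f-F\|_\infty$. The last assertion follows directly from the decay of $H$. ∎

## 6. Rigidity of three-wave collisions

In this section $d\ge3$, $\Gamma^\circ=\Gamma_{21}^\circ$, and $U$ is the open set of modes occurring in $\Gamma^\circ$. We assume (A1) and:

- **(N1)** For every affine line $\ell$, the set $v^{-1}(\ell)$ contains no piece of hypersurface.
- **(N2)** Collisions with noncollinear velocities are dense in $\Gamma^\circ$.

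**Proposition 9.**

(a) Let $g_n$ be measurable, with $\sup_n|\{|g_n|>A\}|\to0$ as $A\to\infty$. Suppose $\Delta g_n\to0$ locally in measure on $\Gamma^\circ$. Then a subsequence converges in measure on $U$ to a smooth invariant. In particular, measurable invariants are smooth.

(b) On each connected component of $U$, an invariant satisfies $\nabla\psi=\lambda v+b$ with constant $\lambda,b$. These constants agree at the three modes of any collision in $\Gamma^\circ$.

(c) Each connected component of $U$ lies in one class.

The smoothing argument is in the spirit of Járai [J]. The local absence of further smooth invariants for $d\ge3$ goes back to Zakharov and Schulman [ZS].

*Proof of (a) and (c).* Fix $k\in U$ and a collision in $\Gamma^\circ$ with modes $k,p,p'$. Let $\ell$ be the line through $v(p)$ and $v(p')$.

With $p$ fixed, each of its partners ranges over a hypersurface. By (N1), we can choose a collision in $\Gamma^\circ$ with modes $p,q_1,q_2$ such that $v(q_1),v(q_2)\notin\ell$. Choose a collision with modes $p',q_3,q_4$ in the same way.

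By (S), nearby triples of collisions sharing modes in this pattern form a manifold $\mathcal T$. Its three projections to $\Gamma^\circ$ are submersions.

Each map $(k,q_j)$ is also a submersion near the chosen point. Indeed, when $\dot k=0$, the variation $\dot p$ is any vector orthogonal to $v(p)-v(p')$. The only constraint on $\dot q_1$ is
$$(v(p)-v(q_2))\cdot\dot p=\pm(v(q_1)-v(q_2))\cdot\dot q_1 .$$
Since $v(q_2)\notin\ell$, it can be met for every $\dot q_1$. The other $q_j$ are treated in the same way.

The image of $(k,q_1)$ therefore contains a product of open sets. So classes are open, which proves (c).

Use local coordinates $(k,y)$ on $\mathcal T$, with $k$ in a small closed ball $V$. Fix a smooth probability density in $y$ with small support. For each $k\in V$, the mode $q_j(k,y)$ has a density $\mathcal K_j(k,q)$. These kernels are smooth, with $q$ supported in a fixed compact subset of $U$. Combining the three collision relations gives, with fixed signs,
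$$g_n(k)-\sum_{j=1}^4\pm g_n(q_j(k,y))\to0\quad\text{in measure.}\tag{12}$$

The kernels are bounded. Hence there is $A$ such that, for every $n$ and $k\in V$, all four $|g_n(q_j)|$ are at most $A$ with probability at least $1/2$. Then (12) implies
$$|\{k\in V:|g_n(k)|>4A+1\}|\to0.$$

By a finite covering, on any compact subset of $U$ we may truncate $g_n$ at a fixed level, changing it only on sets whose measure tends to zero. The truncations $\tilde g_n$ still satisfy (12). By bounded convergence,
$$\tilde g_n-\sum_j\pm\int\mathcal K_j(\cdot,q)\,\tilde g_n(q)\,dq\to0\quad\text{in }L^1(V).$$
The integrals are bounded in every $C^r(V)$. Arzelà–Ascoli and a diagonal argument give a smooth limit on $U$. By (S), this limit is an invariant.

*Proof of (b).* By Lagrange multipliers, there are unique smooth functions $\lambda,b$ on $\Gamma^\circ$ such that $\nabla\psi(k_i)=\lambda v_i+b$ for $i=1,2,3$. Differentiating gives
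$$B_i\dot k_i=\dot\lambda\,v_i+\dot b,\qquad B_i=\nabla^2\psi(k_i)-\lambda\nabla^2\omega(k_i).$$

Let $T_i$ be the tangent subspace where $\dot k_i=0$. At a noncollinear collision, the map $\dot k_1$ sends $T_2$ and $T_3$ onto the distinct hyperplanes $(v_1-v_3)^\perp$ and $(v_1-v_2)^\perp$. Thus it sends $T_2+T_3$ onto $\mathbb R^d$. Consequently $T_1+T_2+T_3$ is the whole tangent space.

Since $d\ge3$, there is $w\ne0$ orthogonal to all $v_i-v_j$. Then $B_iw\cdot\dot k_i$ is independent of $i$. Evaluating on $T_2+T_3$ gives $B_1w=0$. By symmetry, (N2) and continuity, $\det B_i=0$ everywhere, for each $i$.

Where $\nabla^2\omega(k_i)$ is invertible, this leaves only finitely many possible values of $\lambda$ for a fixed $k_i$. So $\dot\lambda=0$ on $T_i$, and then $\dot b=0$ on $T_i$ as well. Thus $d\lambda$ and $db$ vanish on a dense subset of $\Gamma^\circ$, hence everywhere.

By (S), $\nabla\psi=\lambda v+b$ with constant coefficients near every point of $U$. The coefficients are unique, because $v$ is nowhere locally constant. They are therefore constant on each component. ∎

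## 7. Proof of Theorem 3

### Part (a)

**The hypotheses of §6.** Here $v(k)=2(\sin k^j)_j$, so (A1) holds and $v$ is finite-to-one. The sets below are semialgebraic in sines and cosines. The preimage of a line has dimension at most one, which gives (N1).

Collinearity of $v(x),v(y),v(x+y)$ means that
$$\beta_1\sin x^j+\beta_2\sin y^j+\beta_3\sin(x^j+y^j)=0\qquad(j=1,2,3)$$
for some $\beta\ne0$ with $\sum\beta_i=0$. For fixed $\beta$ this set has dimension at most three, and $\beta$ ranges over a projective line. So the collinear set has dimension at most four, whereas $\dim\Gamma_{21}=5$. This proves (N2). It also shows that $\Gamma_{21}\setminus\Gamma^\circ$ is null.

**The collision region.** Resonance of $(x,y,x+y)$ means $\sum_j\gamma(x^j,y^j)=\omega_0$, where, for scalar arguments and $p=x+y$,
$$\begin{aligned}\gamma(x,y)&=8\sin\tfrac x2\sin\tfrac y2\cos\tfrac{x+y}2\\&=4\sin\tfrac x2\,\big[\sin(y+\tfrac x2)-\sin\tfrac x2\big]\\&=4\cos\tfrac p2\,\big[\cos(x-\tfrac p2)-\cos\tfrac p2\big].\end{aligned}$$
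Consequently
$$\max_y\gamma=1-\big(2|\sin\tfrac x2|-1\big)^2,\qquad\max_{x+y=p}\gamma=1-\big(2|\cos\tfrac p2|-1\big)^2.\tag{13}$$

With one mode fixed, a collision in $\Gamma^\circ$ is a noncritical point of $\sum_j\gamma$. The maximum of that sum therefore exceeds $\omega_0$. By (13), $k_1,k_2\in U_1$ and $k_3\in U_2$.

Conversely, fix $k_1\in U_1$ or $k_3\in U_2$. The sum takes the value $0$ and also a value above $\omega_0$. Its $\omega_0$-level separates $\mathbb T^3$, so it has dimension two. Critical points of $\sum\alpha_j\sin(y^j+c_j)$ at a nonextreme level have dimension at most one. The other coincidences of velocities occur at finitely many points. Hence the mode occurs in $\Gamma^\circ$, and the two definitions of $U$ agree.

**Connected components.** In each closed octant, $U_1$ is a ball intersected with a cube in the coordinates $|\sin(k^j/2)|$. It is therefore connected, and it contains the point with all $|k^j|=\pi/3$. Likewise $U_2$ is connected in each closed octant.

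For $s,c\ge0$ with $s^2+c^2=1$,
$$(2s-1)^2+(2c-1)^2\ge6-4\sqrt2,$$
with equality at $s=c$. Hence $U_1$ and $U_2$ meet exactly when $\omega_0<6\sqrt2-6$. In that case both contain all the points with $|k^j|=\pi/2$.

*Suppose $\omega_0<2$.* Then $U_1$ contains every coordinate circle through the points $(\pm\pi/3,\pm\pi/3,\pm\pi/3)$. So $U$ is connected. Integrating $\nabla\psi=\lambda v+b$ around these circles gives $b=0$. The relation $\Delta\psi=0$ removes the additive constant.

*Suppose $\omega_0\ge2$.* Then $U$ avoids the planes $k^j=0$ and $k^j=\pi$, so no $\gamma(x^j,y^j)$ vanishes on $\Gamma^\circ$. Since $\gamma\le1$, resonance gives $\gamma(x^j,y^j)\ge\omega_0-2\ge0$. Each term is therefore positive.

By the product formula for $\gamma$, the numbers $x^j,y^j$ have the same sign and $|x^j+y^j|<\pi$. Thus each collision stays in one octant and conserves $k$ as a vector of $\mathbb R^3$. There are no umklapp processes, in Peierls's terminology [P].

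By Proposition 9, each octant carries one class, on which $\psi-\lambda\omega-b\cdot k$ is locally constant. Its values $c_1$ on $U_1$ and $c_2$ on $U_2$ must satisfy $c_2=2c_1$. If the two sets meet, both values vanish. All the functions listed in the table are invariants, so (a) is proved. ∎

**The counterexample to [RST].** Let $2<\omega_0<3$. All resonant modes lie in a compact subset of the open octants. Choose a smooth periodic $\chi$ equal to $k^1$ on that set. For small $\varepsilon\ne0$, the function
$$f=\frac1{\omega+\varepsilon\chi}$$
is a smooth positive stationary solution. It does not equal $1/(a\omega)$ on any subset of $U$ of positive measure. The faulty step in [RST] is the discarding of $b\cdot k$ in the classification of invariants. As I recall, an earlier version of that paper retained this term.

### Part (b)

Lemmas 4 and 5 apply. Since $S(f)\le\log\bar M$, we have $\int_0^\infty D_N\,dt<\infty$. With $g=1/f$,
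$$\Pi f\,(g_1+g_2+g_3)^2=\Pi f\,(\Delta g)^2+4(f_1+f_2).$$
Cauchy–Schwarz in (1), together with (A3), therefore gives
$$\|\partial_t\log f\|_1\le D_N^{1/2}(D_N+C\bar M)^{1/2}.$$
Choose $s_n\in[t_n,t_n+1]$ with $D_N(f(s_n))\to0$. The last estimate shows that $\|\log f(t_n)-\log f(s_n)\|_1\to0$.

By (6) and (A3), collisions with some $f_i\notin[A^{-1},A]$ have measure $O(1/\log A)$. On the remaining collisions, the integral of $(\Delta g)^2$ is at most $A^5D_N$. Thus $\Delta g(s_n)\to0$ in measure.

By (6), Proposition 9 applies, and a subsequence of $g(s_n)$ converges in measure to an invariant $\psi$. By (6) and Fatou's lemma, $\psi>0$ a.e. and $1/\psi\in L^1(U)$. Hence $f(t_n)\to1/\psi$ in measure along that subsequence.

If the sequence is uniformly integrable, the convergence holds in $L^1(U)$. Then $1/\psi$ has the same conserved quantities as $f_0$. Two such limits $1/\psi$ and $1/\psi'$ satisfy
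$$0=\int_U(\psi-\psi')\Big(\frac1{\psi'}-\frac1\psi\Big)=\int_U\frac{(\psi-\psi')^2}{\psi\psi'},$$
so they coincide. This proves (b). ∎

### Part (c)

Let $U^+$ be the part of $U$ in the positive octant. Let $k_*=(\pi/3,\pi/3,\pi/3)$, and define on $U^+$
$$\psi_*=\omega-\sqrt3\,(k^1+k^2+k^3)+c(\mathbf 1_{U_1}+2\,\mathbf 1_{U_2}),$$
with $c$ chosen so that $\psi_*(k_*)=0$.

Since $3-\omega_0\le9-6\sqrt2<(\sqrt3-1)^2$, every coordinate is less than $2\pi/3$ on the closure of $U_1\cap U^+$. On this set $\partial_j\psi_*=2\sin k^j-\sqrt3$, so $\psi_*\asymp|k-k_*|^2$.

On $U_2\cap U^+$ we have $\psi_*(k_3)=\psi_*(k_1)+\psi_*(k_2)$ for some collision. This is bounded below by a positive constant, because $(k_*,k_*,2k_*)$ is not resonant. Thus $1/\psi_*\in L^1(U^+)$.

Fix $m>0$. On the five-dimensional space of invariants on $U^+$, define
$$\Lambda(\varphi)=\int_{U^+}\frac\varphi{\psi_*}+m\varphi(k_*).$$
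The functionals $\varphi\mapsto\int_{U^+}\varphi f_0$, with $f_0$ smooth and positive on $\mathbb T^3$, form an open convex cone. If $\Lambda$ lay outside it, separation would give a nonzero invariant $\varphi\ge0$ with $\Lambda(\varphi)\le0$, which is impossible. Choose $f_0$ representing $\Lambda$.

Suppose some sequence $f_N(t_n)$ with $t_n\to\infty$ were uniformly integrable. By the proof of (b), an a.e. positive invariant $\psi$ would satisfy $\int_{U^+}\varphi/\psi=\Lambda(\varphi)$ for all invariants $\varphi$. Taking $\varphi=\psi-\psi_*$ gives
$$-\int_{U^+}\frac{(\psi-\psi_*)^2}{\psi\psi_*}=m\psi(k_*)\ge0 .$$
So $\psi=\psi_*$ on $U^+$. Taking $\varphi=\omega$ then gives $m\omega(k_*)=0$, a contradiction. The final assertion follows from the continuation criterion in Lemma 5. ∎

## References

- [BK] J. Bricmont, A. Kupiainen, *Approach to equilibrium for the phonon Boltzmann equation*, arXiv:math-ph/0703014.
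- [BLR] M. Blum, M. Luby, R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).
- [CI] J.-C. Cuenin, I. A. Ikromov, *Sharp time decay estimates for the discrete Klein–Gordon equation*, arXiv:2011.12076.
- [CL] S. Cai, X. Lu, *The spatially homogeneous Boltzmann equation for Bose–Einstein particles: rate of strong convergence to equilibrium*, arXiv:1808.04038.
- [EGLM] M. Escobedo, P. Germain, J. La, A. Menegaki, *Entropy maximizers for kinetic wave equations set on tori*, arXiv:2412.16026.
- [EM] M. Escobedo, A. Menegaki, *Global well-posedness near Rayleigh–Jeans equilibria for the cubic NLS wave kinetic equation*, arXiv:2608.19483.
- [EV] M. Escobedo, J. J. L. Velázquez, *On the theory of weak turbulence for the nonlinear Schrödinger equation*, Mem. Amer. Math. Soc. 238 (2015).
- [GLM] P. Germain, J. La, A. Menegaki, *Stability of Rayleigh–Jeans equilibria in the kinetic FPU equation*, arXiv:2409.01507.
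- [J] A. Járai, *Regularity Properties of Functional Equations in Several Variables*, Springer, 2005.
- [LL] W. Li, X. Lu, *Global existence of solutions of the Boltzmann equation for Bose–Einstein particles with anisotropic initial data*, arXiv:1706.06235.
- [M] A. Menegaki, *$L^2$-stability near equilibrium for the 4 waves kinetic equation*, Kinet. Relat. Models 17 (2024).
- [MX] A. Menegaki, H. Xiang, *The inhomogeneous kinetic FPUT equation near Rayleigh–Jeans equilibria*, arXiv:2610.34636.
- [P] R. Peierls, *Zur kinetischen Theorie der Wärmeleitung in Kristallen*, Ann. Phys. 395 (1929).
- [RST] B. Rumpf, A. Soffer, M.-B. Tran, *On the wave turbulence theory: ergodicity for the elastic beam wave equation*, arXiv:2108.13223.
- [S1] H. Spohn, *The phonon Boltzmann equation, properties and link to weakly anharmonic lattice dynamics*, J. Stat. Phys. 124 (2006).
- [S2] H. Spohn, *Collisional invariants for the phonon Boltzmann equation*, arXiv:math-ph/0605069.
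- [ST] G. Staffilani, M.-B. Tran, *Entropy structures and long-time relaxation for 3-wave kinetic equations*, arXiv:2605.10788.
- [V] C. Villani, *Cercignani's conjecture is sometimes true and always almost true*, Comm. Math. Phys. 234 (2003).
- [ZS] V. E. Zakharov, E. I. Schulman, *Degenerative dispersion laws, motion invariants and kinetic equations*, Physica D 1 (1980); *On additional motion invariants of classical Hamiltonian wave systems*, Physica D 29 (1988).
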